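\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Var}{Var}
\renewcommand{\ge}{\geqslant}
\renewcommand{\le}{\leqslant}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
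\newcommand{\cV}{\mathcal{V}}
\newcommand{\cEnd}{\mathcal{E}\!\mathit{nd}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[Existence of Ulrich modules in positive characteristic]{Existence of Ulrich modules over standard graded rings of positive characteristic, and some applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every standard graded CM (Cohen-Macaulay) algebra over a field of positive characteristic has a maximal CM Ulrich module of full support. The algebra need not be a domain, or even reduced. More generally, a standard graded algebra over such a field has a maximal CM Ulrich module if and only if it has a graded maximal CM module. We deduce the existence of Ulrich modules over a class of local rings of positive characteristic that includes the strict complete intersections. In characteristic zero, we obtain Ulrich modules over all high Veronese subrings of reduced standard graded CM algebras. The same construction shows that every stable vector bundle on a smooth projective variety is a tensor factor of an Ulrich bundle for some multiple of the polarization.
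\end{abstract}

\maketitle

\section{Introduction}

\begin{setup}\label{setup}
Throughout, $k$ is a field and $R$ is a standard graded $k$-algebra with irrelevant ideal $\fm$. Modules are finitely generated and sheaves are coherent. An MCM (maximal Cohen-Macaulay) module is nonzero by convention.
\end{setup}

As in \cite{DG22}, a nonzero CM module $M$ is \emph{Ulrich} if its multiplicity $e(M)$ equals its number of generators $\mu(M)$. Let $X$ be a projective $k$-scheme of dimension $n\ge1$. A nonzero sheaf $\cM$ on $X$ is \emph{MCM} if $\depth \cM_x=n$ at each closed point $x$ of its support. A nonzero sheaf $\cU$ is \emph{Ulrich} for a very ample line bundle $L$ if $H^*(X,\cU\otimes L^{-i})=0$ for $1\le i\le n$.

Dey and Ghosh \cite{DG22} show that Ulrich modules detect finiteness of projective and injective dimension, and that over CM rings they have maximal complexity. In \cite[Sec.~4]{DG22} they recall the problem underlying all such results, raised by Ulrich \cite[Sec.~3]{Ulr84}: does every CM ring have an MCM Ulrich module? The answer is positive for standard graded CM domains of dimension two \cite{BHU87} and for strict complete intersections \cite{HUB91}. For general local rings it is negative \cite{IMWZ24}. The geometric form of the problem, due to Eisenbud and Schreyer \cite{ESW03}, has a negative answer for smooth complex surfaces \cite{Ang26}. We settle Ulrich's question for standard graded rings of positive characteristic.

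\begin{theorem}[See \ref{thm:main} and \ref{cor:equiv}]\label{intro:main}
Suppose that $\operatorname{char}k>0$.
\begin{enumerate}[\rm(1)]
\item If $R$ is CM, then it has a graded MCM Ulrich module of full support.
\item For every graded MCM $R$-module $M$, there is a graded MCM Ulrich module $U$ with $\Supp U=\Supp M$.
\item If $\dim R\ge2$, then $R_\fm$ has an MCM Ulrich module if and only if $\Proj R$ has an MCM sheaf.
\end{enumerate}
\end{theorem}

In positive characteristic, Ma \cite{Ma23} and Iyengar, Ma and Walker \cite{IMW22} constructed sequences of graded modules that are Ulrich in the limit, and Pine \cite{Pin26} obtained Ulrich bundles on smooth surfaces. The closest earlier result is due to Coskun and Nuer \cite{CN26}. Extending the case of surfaces \cite{CH20}, they prove that an \emph{integral CM} projective variety has Ulrich bundles for all large multiples of an ample divisor. A Frobenius pushforward turns a statement of this kind into Theorem~\ref{intro:main}(1) for domains over an algebraically closed field, and we do not claim that case as new. We know their theorem through the statement given in \cite{ACM26}. We do not use it, and we have not compared the proofs.

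One cannot reduce Theorem~\ref{intro:main}(1) to domains by passing to an irreducible component. Every graded domain is a component of a complete intersection, so such a reduction would require MCM modules over arbitrary domains. In characteristic zero these need not exist, even locally \cite{OAI26}. Our argument treats all components together. It rests on a criterion, Theorem~\ref{thm:criterion}, for a vector bundle on $\PP^n$ with an algebra of endomorphisms. The criterion has the following consequences in every characteristic.

\begin{theorem}[See \ref{thm:reduced} and \ref{thm:stable}]\label{intro:sheaves}
Let $X\subseteq\PP^N$ be a projective scheme of positive dimension over an algebraically closed field.
\begin{enumerate}[\rm(1)]
\item Suppose that $X$ is reduced, and let $\cM$ be an MCM sheaf on $X$. For all $d\gg0$, there is an Ulrich sheaf for $\cO_X(d)$ with the same support as $\cM$.
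\item Suppose that $X$ is smooth and connected, and let $\cM$ be a slope-stable vector bundle. For all sufficiently large and divisible $d$, there is a vector bundle $\cE$ such that $\cM\otimes\cE$ is Ulrich for $\cO_X(d)$.
\end{enumerate}
\end{theorem}

For curves, part (2) is a theorem of Faltings \cite{Fal93}. Finally, we apply Theorem~\ref{intro:main} to local rings that need not carry any grading.

\begin{theorem}[See \ref{thm:local}]\label{intro:local}
Suppose that $\operatorname{char}k>0$. Let $k[z_1,\dots,z_s]/J$ be a graded CM algebra of codimension $c$, where $\deg z_u=w_u\ge1$. Let $(Q,\fn)$ be a regular local ring containing $k$, and let $f_u\in\fn^{w_u}$ have class $f_u^*\in\fn^{w_u}/\fn^{w_u+1}$. If the ideal $J(f^*)$ of $\gr_\fn Q$ has height $c$, then $Q/J(f)$ has an MCM Ulrich module.
\end{theorem}

Here $J(f)$ is the ideal obtained by substituting $f_u$ for $z_u$. The case $J=(z_1,\dots,z_s)$ is that of strict complete intersections.

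Several ingredients of the proof come from earlier work. Line bundles on $(\PP^1)^n$ of multidegree close to $(d,2d,\dots,nd)$ are used in \cite{ES09,IMW22}. Rescaling the polarization by Frobenius goes back to the construction of graded MCM modules by Hartshorne, Hochster, and Peskine and Szpiro; see also \cite{Ma23}. Passing from semistability to an invertible matrix, and thus to the vanishing of cohomology, is in the spirit of \cite{Fal93,ACK07}. The work here lies in two steps. We prove exact semistability of multiplication maps on intermediate cohomology (Proposition~\ref{prop:semistable}). We then balance the components of a reducible scheme by adding to an MCM sheaf its dual (Lemma~\ref{lem:balance}).

\section{Growth of subspaces under multiplication}\label{sec:growth}

In this section, we estimate how much a space of cohomology classes on $(\PP^1)^n$ grows when it is multiplied by all polynomials of a given multidegree. \emph{In Sections~\ref{sec:growth}--\ref{sec:sheaves}, the field $k$ is algebraically closed.} The \emph{density} of a subspace $S\subseteq V$ is $\dim S/\dim V$. The density of a subset of a finite set is defined in the same way.

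\begin{setup}\label{setup:P}
Let $P=(\PP^1)^n$, with affine coordinates $t_1,\dots,t_n$. Put $\one=(1,\dots,1)$, and read inequalities in $\ZZ^n$ coordinatewise. For $a\in\ZZ^n$ with no coordinate equal to $-1$, let $m(a)$ be the number of negative coordinates. Put
\[
I_a=\prod_j I_{a_j},\qquad
I_{a_j}=\begin{cases}\{0,\dots,a_j\}&\text{if }a_j\ge0,\\ \{a_j+1,\dots,-1\}&\text{if }a_j\le-2,\end{cases}
\qquad v(a)=|I_a|=\prod_j|a_j+1|.
\]
By the K\"unneth formula, the only nonzero cohomology group of $\cO(a)$ is $W_a:=H^{m(a)}(P,\cO(a))$. It has the \v{C}ech basis $\{t^l:l\in I_a\}$. Suppose that $a\le b$ have the same negative positions. For $0\le u\le b-a$, the section $t^u$ of $\cO(b-a)$ sends $t^l\in W_a$ to $t^{l+u}\in W_b$ if $l+u\in I_b$, and to zero otherwise.
\end{setup}

\begin{lemma}\label{lem:cohomology}
Let $\cG$ be a vector bundle on $P$. If $\min_j|a_j|$ is large enough, then $H^i(P,\cG(a))=0$ for $i\ne m(a)$, and
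\[
\dim H^{m(a)}(P,\cG(a))=v(a)\Big(\rank\cG+O\big(1/\min_j|a_j|\big)\Big).
\]
The implied constant depends only on $\cG$.
\end{lemma}

\begin{proof}
By the syzygy theorem over the multihomogeneous coordinate ring, $\cG$ has a finite left resolution by sums of line bundles $\cO(-w)$. When all $|a_j|$ are large, each $\cO(a-w)$ that occurs has cohomology only in degree $m(a)$. This gives the vanishing for $i>m(a)$. The same argument for $\cG^\vee$, with Serre duality, gives it for $i<m(a)$. Finally, $\chi(\cG(a))/\chi(\cO(a))$ is the alternating sum, over the resolution, of the numbers $\prod_j(1-w_j/(a_j+1))$.
\end{proof}

\begin{definition}
Let $0<\lambda\le1$. A pair $a\le b$ in $\ZZ^n$ is \emph{$\lambda$-separated} if, for each $j$, the integers $a_j,b_j$ are both $\ge0$ or both $\le-2$, and
\[
b_j-a_j\ge\lambda\max\{|a_j+1|,|b_j+1|\}.
\]
For such a pair and a function $f\colon I_a\to[0,1]$, define $f^+\colon I_b\to[0,1]$ by
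\[
f^+(y)=\max\{f(l): l\in I_a,\ 0\le y-l\le b-a\}.
\]
The set on the right is never empty. We write $\EE$ and $\Var$ for the mean and variance of a function on a finite set. For $0<\kappa\le1$, put
\[
\Phi_\kappa(x)=x+\kappa x(1-x).
\]
This is an increasing, $2$-Lipschitz map of $[0,1]$ to itself.
\end{definition}

\begin{lemma}\label{lem:boxes}
Let $a\le b$ be $\lambda$-separated in $\ZZ^n$, and put $\kappa_n=2^{-n}\min\{\kappa,\lambda\}$. Then $\EE\,\Phi_\kappa(f^+)\ge\Phi_{\kappa_n}(\EE f)$ for every $f\colon I_a\to[0,1]$.
\end{lemma}

\begin{proof}
We first show that, in one variable, every $\psi\colon I_a\to[0,1]$ satisfies
\begin{equation}\label{eq:variance}
\EE\psi^+\ge\EE\psi+\lambda\Var\psi .
\end{equation}
Put $g=b-a$. Let $\Lambda\subseteq I_a$ have density $\sigma$, and let $\Lambda^+=(\Lambda+\{0,\dots,g\})\cap I_b$. We claim that $\Lambda^+$ has density at least $\Phi_\lambda(\sigma)$ in $I_b$. This is clear if $\Lambda=\varnothing$ or $\Lambda^+=I_b$, so assume neither holds.

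If $a\ge0$, then $|\Lambda^+|\ge|\Lambda|+g$ and $v(b)=v(a)+g$. The density is therefore at least $\sigma+\lambda(1-\sigma)$. If $b\le-2$, then $(I_b\smallsetminus\Lambda^+)-\{0,\dots,g\}$ is contained in $I_a\smallsetminus\Lambda$. Hence $v(b)-|\Lambda^+|+g\le v(a)-|\Lambda|$. Since $v(a)=v(b)+g$, we get $|\Lambda^+|\ge|\Lambda|$, and the density is at least $(1+\lambda)\sigma$. This proves the claim.

Apply the claim to the sets $\{\psi>s\}$, of density $\sigma_s$, and integrate over $s\in[0,1]$. With $l,l'$ independent and uniform in $I_a$, we obtain
\[
\EE\psi^+-\EE\psi\ge\lambda\int_0^1\sigma_s(1-\sigma_s)\,ds
=\frac\lambda2\,\EE|\psi(l)-\psi(l')|\ge\lambda\Var\psi .
\]

We now prove the lemma by induction on $n$, the case $n=0$ being trivial. Put $\sigma=\EE f$, and let $F(l_1)$ be the mean of $f(l_1,-)$. If $0\le y_1-l_1\le b_1-a_1$, then by induction the mean of $\Phi_\kappa(f^+(y_1,-))$ is at least $\Phi_{\kappa_{n-1}}(F(l_1))$, and hence at least $F(l_1)$. Applying \eqref{eq:variance} to $\Phi_{\kappa_{n-1}}\circ F$ and to $F$ gives
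\[
\EE\,\Phi_\kappa(f^+)\ge\sigma+\kappa_{n-1}\EE\big(F(1-F)\big)
\quad\text{and}\quad
\EE\,\Phi_\kappa(f^+)\ge\sigma+\lambda\Var F .
\]
Take the average of these inequalities, and use $\EE(F(1-F))+\Var F=\sigma(1-\sigma)$.
\end{proof}

\begin{para}\label{para:leading}
We pass from subspaces to functions by taking lowest terms. Let $U$ be a finite-dimensional vector space, and let $S\subseteq W_a\otimes U$ be a subspace. For $l\in I_a$, let $S_l\subseteq U$ consist of the coefficients of $t^l$ in those elements of $S$ that have no term lexicographically below $t^l$. Then $\dim S=\sum_l\dim S_l$.

Let $M(t)$ be a polynomial with coefficients in $\Hom_k(U,U')$, and let $u\ge0$. Suppose that $t^uM(t)$ has multidegree at most $b-a$ and maps $S$ into $S'\subseteq W_b\otimes U'$. The multiplication rule in Setup~\ref{setup:P} gives
\begin{equation}\label{eq:leading}
M(0)\,S_l\subseteq S'_{l+u}\qquad\text{whenever } l\in I_a\text{ and } l+u\in I_b .
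\end{equation}
\end{para}

The next estimate has no error term. This is what allows us to handle very small and very large subspaces.

\begin{lemma}\label{lem:extreme}
Let $a\le b$ be $\lambda$-separated, and put $\theta=2^{-n-2}\lambda$. Let $N\ge1$, and let $S\subseteq W_a^N$ and $S'\subseteq W_b^N$ be subspaces with $H^0(\cO(b-a))\cdot S\subseteq S'$.
\begin{enumerate}[\rm(1)]
\item If $\dim S\le v(a)/2$, then $\dim S'/v(b)\ge(1+\theta)\dim S/v(a)$.
\item If $\operatorname{codim}S'\le v(b)/2$, then $\operatorname{codim}S/v(a)\ge(1+\theta)\operatorname{codim}S'/v(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Filter both spaces by the $N$ coordinates. Dimensions and codimensions add over the graded pieces, and the hypotheses pass to each piece. So we may assume that $N=1$. Let $\sigma,\sigma'$ be the densities of $S,S'$. By \eqref{eq:leading} and Lemma~\ref{lem:boxes}, applied with $\kappa=1$ to $f(l)=\dim S_l\in\{0,1\}$, we have
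\[
\sigma'\ge\sigma+4\theta\sigma(1-\sigma).
\]
This gives (1). In (2) we have $\sigma'\ge1/2$. If $\sigma\ge1/4$, then $1-\sigma'\le(1-\theta)(1-\sigma)$. If $\sigma<1/4$, then $1-\sigma\ge\frac32(1-\sigma')$. In both cases (2) follows.
\end{proof}

\section{Maps that are bijective on cohomology}\label{sec:criterion}

Here we prove the criterion from which all our Ulrich sheaves are obtained.

\begin{setup}\label{setup:criterion}
Let $\cF$ be a vector bundle of rank $e\ge1$ on $\PP^n$, where $n\ge1$. Let $\cB\subseteq\cEnd(\cF)$ be a coherent $\cO$-subalgebra containing the identity. Assume that some line $\ell\subseteq\PP^n$ has the following property:
\begin{equation}\tag{$*$}\label{star}
\parbox{0.82\linewidth}{every nonzero proper subbundle of $\cF|_\ell$ that is preserved by $\cB|_\ell$ has smaller slope than $\cF|_\ell$.}
\end{equation}
Multiplication of $n$ binary linear forms defines a symmetric finite flat morphism $q\colon P\to\PP^n$ with $q^*\cO(1)=\cO(\one)$. It maps all the axes $\ell_i=\{t_j=0\text{ for }j\ne i\}$ isomorphically onto one line. After composing $q$ with an automorphism of $\PP^n$, we assume that this line is $\ell$.
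\end{setup}

\begin{theorem}\label{thm:criterion}
In Setup~\ref{setup:criterion}, for every $d\gg0$ there are $A\in\ZZ^n$, vectors $G_1,\dots,G_n\ge0$ in $\ZZ^n$, and positive integers $r,s_1,\dots,s_n$ with $r\ge n+\sum_b s_b$, such that the following holds. For a general matrix
\[
\varphi\colon (q^*\cF)(A)^{r}\longrightarrow\bigoplus_{b=1}^n(q^*\cF)(A+G_b)^{s_b}
\]
with entries in the spaces $H^0(P,(q^*\cB)(G_b))$, each of the maps $\varphi\otimes\cO(-id\one)$, $1\le i\le n$, is bijective on all cohomology groups.
\end{theorem}

We fix the numerical data first, and then prove some lemmas. For the rest of this section, $\cF$ and $\cB$ denote the pullbacks to $P$. As $q$ is flat, $\cB$ is still a subalgebra of $\cEnd(\cF)$.

\begin{para}\label{para:choices}
We choose constants $\varepsilon$, $c$, $a$, in this order, and then let $d\to\infty$.

Let $C(\varepsilon)$ be the $n\times n$ matrix with entries
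\begin{equation}\label{eq:C}
C(\varepsilon)_{ib}=(1+\delta_{ib})\prod_{j\ne i}\Big(1+\frac{\varepsilon(1+\delta_{jb})}{j-i}\Big).
\end{equation}
The matrix $C(0)$ is invertible, and $C(0)^{-1}\one=\one/(n+1)$. Fix $0<\varepsilon<1/2$ so small that $C(\varepsilon)$ is invertible and $C(\varepsilon)^{-1}\one$ has positive coordinates. Put $\lambda=\varepsilon/(2n)$ and $\theta=2^{-n-2}\lambda$.

Fix $c\ge0$ such that $\cF(c\one)$, $\cF^\vee(c\one)$ and $\cB(c\one)$ are globally generated. Let $a$ be a large integer, independent of $d$. Put $g=\lfloor\varepsilon d\rfloor$, let $\mathbf e_b$ be the $b$th unit vector, and set
\[
A=(a+d,a+2d,\dots,a+nd),\qquad G_b=g(\one+\mathbf e_b),
\]
\[
A_i=A-id\one,\qquad B_{ib}=A_i+G_b .
\]
The $i$th coordinate of $A_i$ is $a$. Its other coordinates, and all coordinates of $B_{ib}$, grow linearly with $d$ in absolute value. In both vectors, exactly the first $i-1$ coordinates are negative. So by Lemma~\ref{lem:cohomology}, the only nonzero cohomology groups of $\cF(A_i)$ and $\cF(B_{ib})$ are
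\[
V_i=H^{i-1}(P,\cF(A_i))\quad\text{and}\quad V'_{ib}=H^{i-1}(P,\cF(B_{ib})).
\]
The space $\cT_b=H^0(P,\cB(G_b))$ acts by linear maps $V_i\to V'_{ib}$.

For $d\gg0$, the pair $A_i\le B_{ib}$ is $\lambda$-separated. This remains true if we add to either vector a vector independent of $d$.

Let $\pr\colon P\to P'=(\PP^1)^{n-1}$ forget the $i$th coordinate. We use a prime for the corresponding operation on multidegrees. Since $a$ is large, $\cF(a\mathbf e_i)$ has no $H^1$ on the fibers of $\pr$. Hence $\cV=\pr_*\cF(a\mathbf e_i)$ is a vector bundle, whose fiber at the origin is $U=H^0(\ell_i,\cF|_{\ell_i}(a))$. Its rank $h=\dim U$ does not depend on $i$. The evaluation map $\operatorname{ev}\colon\pr^*\cV\to\cF(a\mathbf e_i)$ identifies $H^{i-1}(P',\cV(A_i'))$ with $V_i$. By Lemma~\ref{lem:cohomology} on $P'$ and on $P$,
\begin{equation}\label{eq:dims}
\dim V_i=v(A_i')\big(h+O(1/d)\big),\qquad \dim V'_{ib}=v(B_{ib})\big(e+O(1/d)\big).
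\end{equation}
The constants in terms $O(1/d)$ may depend on $a$. They never depend on $d$ or on a subspace under consideration.
\end{para}

The following lemma is the only place where \eqref{star} is used.

\begin{lemma}\label{lem:line}
Suppose that $a$ is large. Let $S_0\subseteq U$ have density $\sigma$. Let $\rho$ be the rank of the smallest subbundle $\cS\subseteq\cF|_{\ell_i}$ that is preserved by $\cB$ and satisfies $S_0\subseteq H^0(\cS(a))$. Then $\rho/e\ge\Phi_{1/(eh)}(\sigma)$.
\end{lemma}

\begin{proof}
This is clear if $\rho=0$ or $\rho=e$, so let $0<\rho<e$. The line bundle summands of $\cF|_{\ell_i}$ have degrees in $[-c,c]$. Hence those of $\cS$ have degrees at most $c$. Assume that $a\ge2ec$, and let $\nu$ be the slope of $\cF|_{\ell_i}$. Then $h=e(a+1+\nu)$.

If $H^1(\cS(a))=0$, then \eqref{star} gives $h^0(\cS(a))<\rho(a+1+\nu)$. Otherwise some summand of $\cS(a)$ has no sections, and
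\[
h^0(\cS(a))\le(\rho-1)(a+1+c)<\rho(a+1-c)\le\rho(a+1+\nu).
\]
In either case $e\dim S_0<\rho h$. Both sides are integers, so $\rho/e\ge\sigma+1/(eh)$.
\end{proof}

\begin{lemma}\label{lem:medium}
Fix a large $a$. There is $\kappa>0$, independent of $d$, with the following property. If $S\subseteq V_i$ has density $\sigma$ and $\cT_bS\subseteq V'_{ib}$ has density $\sigma'$, then
\[
\sigma'\ge\Phi_\kappa(\sigma)-O(1/d).
\]
\end{lemma}

\begin{proof}
Write $P=P'\times\PP^1$, where the last factor has coordinate $t=t_i$ and $P'$ has coordinates $t'$. Write $G_b=(G',g_0)$ and $B_{ib}=(B',a+g_0)$. Choose sections $T_1,\dots,T_N$ generating $\cB(c\one)$. Choose also maps
\[
\alpha\colon\cO_{P'}(-c'\one)\otimes U\longrightarrow\cV
\quad\text{and}\quad
\beta\colon\cF\longrightarrow\cO_P(c\one)^e
\]
such that $\alpha$ is the identity on the fiber at the origin, and $\beta$ is invertible at the origin. Here $c'$ may depend on $a$. Each composite
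\[
M_j=\beta\circ T_j\circ\operatorname{ev}\circ\pr^*\alpha
\]
is a map between sums of line bundles. Thus it is a polynomial $M_j(t',t)$ with coefficients in $\Hom_k(U,k^e)$. None of these choices depends on $d$.

Let $U'$ be the space of $e$-tuples of polynomials in $t$ of degree at most $a+g_0+c$. On cohomology, $\alpha$ and $\beta$ induce maps
\[
W_{A_i'-c'\one}\otimes U\xrightarrow{\ \alpha\ }V_i
\quad\text{and}\quad
V'_{ib}\xrightarrow{\ \beta\ }W_{B'+c\one}\otimes U'.
\]
Put $Z=\alpha^{-1}(S)$ and $Z'=\beta(\cT_bS)$, and let $\zeta,\zeta'$ be their densities. We have $\operatorname{codim}Z\le\operatorname{codim}S$ and $\dim Z'\le\dim\cT_bS$. So \eqref{eq:dims} gives
\begin{equation}\label{eq:zeta}
\zeta\ge\sigma-O(1/d)\quad\text{and}\quad\sigma'\ge\zeta'-O(1/d).
\end{equation}

For every section $p$ of $\cO(G_b-c\one)$, the product $pT_j$ lies in $\cT_b$. Hence $pM_j$ maps $Z$ into $Z'$. Let $\cT_0\subseteq\Hom_k(U,U')$ be the span of the maps $t^wM_j(0,t)$ with $0\le w\le g_0-c$. By \eqref{eq:leading}, applied on $P'$,
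\begin{equation}\label{eq:pieces}
\cT_0Z_l\subseteq Z'_y\qquad\text{if } l\in I_{A_i'-c'\one},\ y\in I_{B'+c\one}\text{ and }0\le y-l\le G'-c\one .
\end{equation}

Let $S_0\subseteq U$ have density $\sigma_0$, and let $\rho$ be as in Lemma~\ref{lem:line}. The $T_j$ generate the algebra $\cB$ as a sheaf, up to twist, and $\beta$ is invertible at the generic point of $\ell_i$. Therefore the vectors $M_j(0,t)x$, for $x\in S_0$, span a subspace of $k(t)^e$ of dimension $\rho$. Choose $\rho$ of them that are independent over $k(t)$, and multiply them by the powers $t^w$. This shows that $\dim\cT_0S_0\ge\rho(g_0-c+1)$. Since $\dim U'=e(a+g_0+c+1)$, Lemma~\ref{lem:line} yields
\begin{equation}\label{eq:fiber}
\dim\cT_0S_0/\dim U'\ge\Phi_{1/(eh)}(\sigma_0)-O(1/d).
\end{equation}

Now put $f(l)=\dim Z_l/h$, so that $\EE f=\zeta$. Form $f^+$ with respect to the $\lambda$-separated pair
\[
A_i'-c'\one\ \le\ B'-(c+c')\one,
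\]
whose difference is $G'-c\one$. The boxes $I_{B'-(c+c')\one}$ and $I_{B'+c\one}$ differ in a proportion $O(1/d)$ of their points. For $y$ in both boxes, \eqref{eq:pieces} and \eqref{eq:fiber} show that $Z'_y$ has density at least $\Phi_{1/(eh)}(f^+(y))-O(1/d)$ in $U'$. Summing over $y$ and applying Lemma~\ref{lem:boxes}, we get
\[
\zeta'\ge\EE\,\Phi_{1/(eh)}(f^+)-O(1/d)\ge\Phi_\kappa(\zeta)-O(1/d),
\]
where $\kappa=2^{1-n}\min\{1/(eh),\lambda\}$. Together with \eqref{eq:zeta}, this proves the lemma.
\end{proof}

\begin{proposition}\label{prop:semistable}
Fix a sufficiently large $a$. Then for all $d\gg0$, all $i,b$, and all subspaces $S\subseteq V_i$,
\[
\frac{\dim\cT_bS}{\dim V'_{ib}}\ge\frac{\dim S}{\dim V_i}.
\]
\end{proposition}

\begin{proof}
Let $\sigma,\sigma'$ be the densities of $S$ and $S'=\cT_bS$. By the choice of $c$, there are an inclusion of a subbundle $\cF\to\cO(c\one)^N$ and a surjection $\cO(-c\one)^N\to\cF$. Apply Lemma~\ref{lem:cohomology} to the cokernel of the first map and to the kernel of the second. For $a$ large and $d\gg0$, we obtain injections and surjections
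\[
W_{A_i-c\one}^N\twoheadrightarrow V_i\hookrightarrow W_{A_i+c\one}^N,
\qquad
W_{B_{ib}-c\one}^N\twoheadrightarrow V'_{ib}\hookrightarrow W_{B_{ib}+c\one}^N .
\]
They commute with multiplication by $H^0(\cO(G_b))\subseteq\cT_b$. By the same lemma, the four ratios
\[
\dim V_i/v(A_i\pm c\one),\qquad \dim V'_{ib}/v(B_{ib}\pm c\one)
\]
equal $e+O(1/a)$, with a constant depending only on $\cF$ and $c$. The number $\theta$ does not depend on $a$. So we may take $a$ so large that all four ratios are at most $2e$, and the quotient of any two is at most $1+\theta$.

If $\sigma\le1/(4e)$, then $\dim S\le v(A_i+c\one)/2$. Lemma~\ref{lem:extreme}(1), applied to the images of $S$ and $S'$ under the injections, gives $\sigma'\ge\sigma$.

If $1-\sigma'\le1/(4e)$, apply Lemma~\ref{lem:extreme}(2) to the preimages of $S$ and $S'$ under the surjections. These have the same codimensions as $S$ and $S'$, so we get $1-\sigma\ge1-\sigma'$.

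It remains to consider the case $\sigma>1/(4e)$ and $1-\sigma'>1/(4e)$. Lemma~\ref{lem:medium} gives $1-\sigma\ge1-\sigma'-O(1/d)\ge1/(8e)$ for $d\gg0$. The same lemma then gives
\[
\sigma'\ge\sigma+\kappa/(32e^2)-O(1/d)>\sigma .\qedhere
\]
\end{proof}

\begin{para}\label{para:ncrank}
We use the following theorem on Kronecker modules. It combines King's criterion \cite{Kin94} with the description of semi-invariants in \cite{DW00}; see also \cite{IQS17}.

\emph{Let $E,E'$ be vector spaces of the same finite dimension. Let $\mathcal L\subseteq\Hom_k(E,E')$ be a subspace such that $\dim\mathcal LS\ge\dim S$ for every subspace $S\subseteq E$. Then, for some $N\ge1$, there is an isomorphism $E^N\to E'^N$ given by a matrix with entries in $\mathcal L$.}

Taking block diagonal matrices, the same holds for every multiple of $N$.
\end{para}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $D$ be the $n\times n$ matrix with entries $\dim V'_{ib}/\dim V_i$. By \eqref{eq:dims} and \eqref{eq:C}, we have $(h/(eg))D\to C(\varepsilon)$ as $d\to\infty$. So for $d\gg0$, the matrix $D$ is invertible, and the coordinates of $D^{-1}\one$ are positive rational numbers. They tend to zero with $1/g$. Clearing denominators, we find positive integers $r,s_1,\dots,s_n$ with $r\ge n+\sum_bs_b$ and
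\begin{equation}\label{eq:weights}
r\dim V_i=\sum_bs_b\dim V'_{ib}\qquad\text{for all }1\le i\le n .
\end{equation}

Fix $i$. Put $E=V_i^r$ and $E'=\bigoplus_b(V'_{ib})^{s_b}$, and let $\mathcal L$ consist of the maps $E\to E'$ given by matrices with entries in the $\cT_b$. For a subspace $S\subseteq E$, let $\overline S\subseteq V_i$ be the sum of its $r$ coordinate projections. Then $\mathcal LS=\bigoplus_b(\cT_b\overline S)^{s_b}$. By Proposition~\ref{prop:semistable} and \eqref{eq:weights},
\[
\dim\mathcal LS\ge r\dim\overline S\ge\dim S .
\]
Thus \ref{para:ncrank} applies. Choose an integer $N$ that works for every $i$, and replace $(r,s_1,\dots,s_n)$ by $N$ times this vector. For each $i$, the matrices $\varphi$ for which $H^{i-1}(\varphi\otimes\cO(-id\one))$ is bijective now form a nonempty open subset of one and the same affine space. These $n$ open sets intersect, and the other cohomology groups are zero.
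\end{proof}

\section{Ulrich sheaves over reduced schemes}\label{sec:sheaves}

In this section, we verify condition \eqref{star} in two situations. We begin with a standard observation; compare \cite[Prop.~2.1]{ESW03}.

\begin{lemma}\label{lem:kernel}
Let $X$ be projective of dimension $n\ge1$, let $\tau\colon X\to\PP^n$ be finite, and put $L=\tau^*\cO(1)$. Let $\psi\colon\cG_0\to\cG_1$ be a map of sheaves such that $\psi\otimes L^{-i}$ is bijective on all cohomology groups for $1\le i\le n$. Then $\tau_*\ker\psi$ is a trivial vector bundle. In particular, $H^*(X,\ker\psi\otimes L^{-i})=0$ for $1\le i\le n$.
\end{lemma}

\begin{proof}
Let $C$ be the complex $\tau_*\cG_0\to\tau_*\cG_1$, and let $C'$ be the cone of the natural map $R\Gamma(C)\otimes_k\cO\to C$. Then $R\Gamma(C'(-i))=0$ for $0\le i\le n$. The line bundles $\cO,\dots,\cO(n)$ generate the bounded derived category of $\PP^n$, so $C'=0$. Hence the cohomology sheaves of $C$ are trivial bundles.
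\end{proof}

Let $\pi\colon X\to\PP^n$ be finite, with $n=\dim X$. By the Auslander-Buchsbaum formula, a nonzero sheaf $\cM$ is MCM if and only if $\pi_*\cM$ is locally free. We identify sheaves on $X$ with $\pi_*\cO_X$-modules on $\PP^n$, and we compute ranks and degrees on $\PP^n$. In particular, for an MCM sheaf $\cM$, the dual bundle $(\pi_*\cM)^\vee$ is an MCM sheaf $\cM^\dagger$ on $X$.

Let $X_1,\dots,X_t$ be the irreducible components of $X$. For $J\subseteq\{1,\dots,t\}$, let $\cM_J\subseteq\cM$ be the subsheaf of sections supported on $\bigcup_{j\in J}X_j$. These subsheaves are preserved by every local endomorphism of $\cM$, and they can violate \eqref{star}.

\begin{example}
Let $X\subseteq\PP^3$ be the union of a smooth plane quartic and a line that meets it and is not contained in its plane. Then $X$ has degree $5$ and $\chi(\cO_X)=-2$. The sections of $\cO_X$ supported on the line form a sheaf $\cO_{\PP^1}(-1)$, with $\chi=0$. On $\PP^1$, this is a subbundle of slope $-1$ in a bundle of slope $-7/5$.
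\end{example}

Adding the dual removes this obstruction for all $J$ at once.

\begin{lemma}\label{lem:balance}
Let $X$ be reduced, and let $\cM$ be an indecomposable MCM sheaf with support $X$. Put $\cN=\cM\oplus\cM^\dagger$. Then $\deg\cN=0$, and $\deg\cN_J<0$ for every nonempty proper subset $J\subseteq\{1,\dots,t\}$.
\end{lemma}

\begin{proof}
The first assertion is clear. Let $J'$ be the complement of $J$. On $\PP^n$, the sheaves $\cM_J$ and $\cM_{J'}$ are nonzero saturated subsheaves of a vector bundle, so they are reflexive. The map
\[
\iota\colon\cM_J\oplus\cM_{J'}\longrightarrow\cM
\]
is an isomorphism at the generic point. Moreover, $(\cM^\dagger)_J=(\cM/\cM_{J'})^\vee$, since both are saturated subsheaves of $\cM^\dagger$ with the same generic fiber. Hence
\[
\deg\cN_J=\deg\cM_J+\deg\cM_{J'}-\deg\cM=-\deg\operatorname{coker}\iota\le0 .
\]
If equality holds, then $\iota$ is an isomorphism in codimension one. By reflexivity it is then an isomorphism. Since $\iota$ is $\cO_X$-linear, this contradicts the indecomposability of $\cM$.
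\end{proof}

\begin{theorem}\label{thm:reduced}
Let $X\subseteq\PP^N$ be a reduced projective scheme of dimension $n\ge1$, and let $\cM$ be an MCM sheaf on $X$. For every $d\gg0$, there is an Ulrich sheaf $\cU$ for $\cO_X(d)$ with $\Supp\cU=\Supp\cM$.
\end{theorem}

\begin{proof}
We may treat the indecomposable summands of $\cM$ separately and add the resulting sheaves. So assume that $\cM$ is indecomposable. Its associated points are generic points of $n$-dimensional components of the reduced scheme $X$. Thus $\cM$ is a sheaf on its reduced support, and we may assume that $\Supp\cM=X$.

Choose a general linear projection $\pi\colon X\to\PP^n$. It is finite, and it is \'etale over a dense open set $\Omega\subseteq\PP^n$. Put
\[
\cN=\cM\oplus\cM^\dagger,\qquad \cF=\pi_*\cN,\qquad \cB=\pi_*\cEnd_{\cO_X}(\cN).
\]
A general line $\ell\subseteq\PP^n$ has the following properties.
\begin{enumerate}[\rm(a)]
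\item It meets $\Omega$.
\item Each torsion-free sheaf $\cF/\pi_*\cN_J$ is locally free along $\ell$.
\item Each curve $X_j\cap\pi^{-1}(\ell)$ is irreducible.
\end{enumerate}
Here (b) holds because the excluded set has codimension at least two, and (c) is Bertini's irreducibility theorem \cite{Jou83}.

Let $K$ be the function field of $\ell$. By (a) and (c), the fiber of $\pi$ over the generic point of $\ell$ is the spectrum of $L_1\times\dots\times L_t$, where each $L_j$ is a field. Over $\Omega$, the scheme $X$ is smooth, and hence $\cN$ is locally free there. It follows that
\[
\cF\otimes K=\bigoplus_jN_j\quad\text{and}\quad\cB\otimes K=\prod_j\End_{L_j}(N_j),
\]
where $N_j$ is a nonzero $L_j$-vector space. The only invariant subspaces are therefore the sums $\bigoplus_{j\in J}N_j$. By (b), the corresponding subbundles of $\cF|_\ell$ are the restrictions $(\pi_*\cN_J)|_\ell$, and these have degree $\deg\cN_J$. So Lemma~\ref{lem:balance} gives \eqref{star}.

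Let $\varphi$ be as in Theorem~\ref{thm:criterion}. Its entries commute with $q^*\pi_*\cO_X$. By the projection formula, $q_*\varphi$ is therefore a map of sheaves on $X$,
\[
\psi\colon\cN\otimes\pi^*q_*\cO(A)^r\longrightarrow\bigoplus_b\cN\otimes\pi^*q_*\cO(A+G_b)^{s_b}.
\]
As $q$ and $\pi$ are finite, $\psi\otimes\cO_X(-id)$ is bijective on cohomology for $1\le i\le n$. Since $r>\sum_bs_b$, the sheaf $\cU=\ker\psi$ has positive rank on every component of $X$. It is Ulrich for $\cO_X(d)$ by Lemma~\ref{lem:kernel}, applied to a finite map $\tau$ with $\tau^*\cO(1)=\cO_X(d)$.
\end{proof}

In the second application, the algebra $\cB$ is as small as possible.

\begin{theorem}\label{thm:stable}
Let $X\subseteq\PP^N$ be smooth and connected of dimension $n\ge1$, and let $\cM$ be a slope-stable vector bundle on $X$. There is $d_0\ge1$ such that, for every $d\gg0$, some vector bundle $\cE$ makes $\cM\otimes\cE$ an Ulrich bundle for $\cO_X(d_0d)$.
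\end{theorem}

\begin{proof}
By Mehta and Ramanathan \cite{MR84}, for a suitable $d_0$ there is a smooth complete intersection curve $C\subseteq X$, cut out by $n-1$ sections of $\cO_X(d_0)$, such that $\cM|_C$ is stable. Add two further sections to obtain a finite map $\pi\colon X\to\PP^n$ with $\pi^*\cO(1)=\cO_X(d_0)$ and $C=\pi^{-1}(\ell)$ for a line $\ell$.

Put $\cF=\pi_*\cM$ and $\cB=\pi_*\cO_X$. The invariant subbundles of $\cF|_\ell$ are the pushforwards of subbundles of $\cM|_C$. Pushforward preserves Euler characteristics and multiplies all ranks by the same number. So the stability of $\cM|_C$ gives \eqref{star}.

Let $Y=X\times_{\PP^n}P$, and let $q'\colon Y\to X$ be the projection, which is finite and flat. The maps $\varphi$ of Theorem~\ref{thm:criterion} are obtained by tensoring maps
\[
\varphi_0\colon\cO_Y(A)^r\longrightarrow\bigoplus_b\cO_Y(A+G_b)^{s_b}
\]
with $q'^*\cM$ and pushing forward to $P$. The line bundles $\cO_Y(G_b)$ are globally generated. Hence failure of surjectivity at a given point is a condition of codimension $r-\sum_bs_b+1>\dim Y$ on $\varphi_0$. A general $\varphi_0$ is therefore surjective. Then $\cE=q'_*\ker\varphi_0$ is a nonzero vector bundle, and $\ker q_*\varphi=\cM\otimes\cE$ as sheaves on $X$. Now apply Lemma~\ref{lem:kernel}.
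\end{proof}

\begin{remark}
Some stability hypothesis is necessary in Theorem~\ref{thm:stable}. An Ulrich bundle has trivial pushforward to $\PP^n$, so it is slope-semistable. If $\cS\subseteq\cM$ has larger slope than $\cM$, then $\cS\otimes\cE$ destabilizes $\cM\otimes\cE$.
\end{remark}

\section{Ulrich modules over rings of positive characteristic}

We return to Setup~\ref{setup}, where $k$ is an arbitrary field. The following lemma translates the results on sheaves into statements about modules.

\begin{lemma}\label{lem:descent}
Let $\dim R=n+1\ge2$, let $\overline k$ be an algebraic closure of $k$, and put $\overline R=R\otimes_k\overline k$. Suppose that $\cU$ is an Ulrich sheaf for $\cO(1)$ on $\Proj\overline R$. Then $R$ has an MCM Ulrich module generated in degree zero, whose support is the cone over the image of $\Supp\cU$ in $\Proj R$.
\end{lemma}

\begin{proof}
Choose a linear Noether normalization $\overline k[x_0,\dots,x_n]\subseteq\overline R$. By Lemma~\ref{lem:kernel} with $\cG_1=0$, the pushforward of $\cU$ to $\PP^n$ is trivial. So the $\overline R$-module $\overline U=\bigoplus_jH^0(\cU(j))$ is free over $\overline k[x_0,\dots,x_n]$, with a basis in degree zero. Hence it is MCM, and $e(\overline U)=\dim\overline U_0=\mu(\overline U)$.

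A presentation of $\overline U$ is defined over a finite extension $k'$ of $k$. Thus $\overline U=U\otimes_{k'}\overline k$ for a graded module $U$ over $R\otimes_kk'$. By faithful flatness, $U$ is MCM, Ulrich, and generated in degree zero. Regarding $U$ as an $R$-module preserves depth, and it multiplies both $e$ and $\mu$ by $[k':k]$. The assertion on supports is immediate.
\end{proof}

\begin{theorem}\label{thm:main}
Suppose that $\operatorname{char}k=p>0$.
\begin{enumerate}[\rm(1)]
\item Let $\dim R\ge2$, and let $\cM$ be an MCM sheaf on $\Proj R$. Then $R$ has an MCM Ulrich module, generated in degree zero, whose support is the cone over $\Supp\cM$.
\item Let $M$ be a graded MCM $R$-module. Then $R$ has an MCM Ulrich module $U$, generated in degree zero, with $\Supp U=\Supp M$.
\end{enumerate}
In particular, every standard graded CM $k$-algebra has a graded MCM Ulrich module of full support.
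\end{theorem}

\begin{proof}
(1) The MCM property is preserved by extension of the field. So by Lemma~\ref{lem:descent}, we may assume that $k$ is algebraically closed, and it suffices to find an Ulrich sheaf for $\cO(1)$ on $X=\Proj R$ with support $\Supp\cM$. Put $n=\dim X$.

The absolute Frobenius $F$ is a finite morphism, and it is the identity on topological spaces. For a finite map $\pi\colon X\to\PP^n$, we have $\pi_*F^\nu_*\cM=F^\nu_*\pi_*\cM$. This sheaf is locally free, because Frobenius is flat on $\PP^n$. Hence $F^\nu_*\cM$ is MCM, with the same support as $\cM$. For $\nu\gg0$ it is annihilated by the nilradical of $\cO_X$, so it is an MCM sheaf on $X_{\rm red}$.

Apply Theorem~\ref{thm:reduced} to this sheaf, with $d=p^\omega$ for a large $\omega$. We obtain an Ulrich sheaf $\cU$ for $\cO_X(p^\omega)$ with $\Supp\cU=\Supp\cM$. Since $F^*\cO_X(1)=\cO_X(p)$, the projection formula gives
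\[
H^*\big(X,(F^\omega_*\cU)(-i)\big)=H^*\big(X,\cU(-ip^\omega)\big)=0\qquad\text{for }1\le i\le n .
\]
So $F^\omega_*\cU$ is the required sheaf.

(2) If $\dim R\ge2$, apply (1) to the sheaf associated with $M$. If $\dim R=0$, take $U=k$. If $\dim R=1$, take $U=M_{\ge j}(j)$ for $j\gg0$. This module has positive depth and constant Hilbert function in degrees $\ge0$, and it is generated in degree zero.
\end{proof}

\begin{corollary}\label{cor:equiv}
Suppose that $\operatorname{char}k>0$ and $\dim R\ge2$. The following conditions are equivalent:
\begin{enumerate}[\rm(1)]
\item $R$ has a graded MCM Ulrich module.
\item $R_\fm$ has an MCM Ulrich module.
\item $R$ has a graded MCM module.
\item $\Proj R$ has an MCM sheaf.
\end{enumerate}
\end{corollary}

\begin{proof}
The implications (1) $\Rightarrow$ (2) and (3) $\Rightarrow$ (4) are clear, and (4) $\Rightarrow$ (1) is Theorem~\ref{thm:main}. For (2) $\Rightarrow$ (3), let $N$ be an MCM Ulrich $R_\fm$-module. We claim that the graded $R$-module $\gr_\fm N$ is MCM. To check this, we may extend the field and assume that it is infinite. Then $\fm N=(\mathbf x)N$ for a system of parameters $\mathbf x$, which is $N$-regular. Hence $\gr_\fm N=\gr_{(\mathbf x)}N$ is free over a polynomial ring in $\dim R$ variables.
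\end{proof}

In characteristic zero, Theorem~\ref{thm:reduced} and Lemma~\ref{lem:descent} give the following.

\begin{corollary}
Suppose that $\operatorname{char}k=0$, and that $R$ is reduced of dimension at least two. If $\Proj R$ has an MCM sheaf, for instance if $R$ is CM, then the Veronese subring $R^{(d)}$ has a graded MCM Ulrich module for every $d\gg0$. \qed
\end{corollary}

Next we pass to local rings. Following \cite{HUB91}, we write elements of a power of the maximal ideal as sums of products.

\begin{theorem}\label{thm:local}
Under the hypotheses of Theorem~\ref{intro:local}, the local ring $Q/J(f)$ has an MCM Ulrich module.
\end{theorem}

\begin{proof}
Write
\[
f_u=\sum_{i=1}^{N}\prod_{j=1}^{w_u}f_{uij}\qquad\text{with }f_{uij}\in\fn .
\]
Let $T=k[y_{uij}]$ be a standard graded polynomial ring. The graded map $k[z]\to T$ given by $z_u\mapsto\sum_i\prod_jy_{uij}$ is flat. Indeed, these elements are nonzero forms in disjoint sets of variables, so they form a regular sequence. Thus $JT$ is a perfect ideal of height $c$, and $T/JT$ is a standard graded CM algebra.

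By Theorem~\ref{thm:main}, the ring $T/JT$ has an MCM Ulrich module $U$ generated in degree zero. Put $\mu=\mu(U)$. After an extension of the field, $U$ modulo a linear system of parameters is $k^\mu$. Therefore the minimal free resolution $\mathbb F$ of $U$ over $T$ is linear of length $c$, with $\rank\mathbb F_i=\mu\binom ci$.

Map $T$ to $Q$ by $y_{uij}\mapsto f_{uij}$. Map it to the polynomial ring $\gr_\fn Q$ by sending $y_{uij}$ to the class of $f_{uij}$ in $\fn/\fn^2$. The complex $\mathbb F\otimes_T\gr_\fn Q$ has length $c$. It is split exact at the primes that do not contain $J(f^*)$, and this ideal has grade $c$. So the complex is acyclic, by the acyclicity lemma of Peskine and Szpiro.

Filter $\mathbb F_i\otimes_TQ$ by the submodules $\fn^{j-i}(\mathbb F_i\otimes_TQ)$. The associated graded complex is $\mathbb F\otimes_T\gr_\fn Q$. It follows that $\mathbb F\otimes_TQ$ is a minimal free resolution of $U'=U\otimes_TQ$, and that $\mathbb F\otimes_T\gr_\fn Q$ resolves $\gr_\fn U'$. Hence $\depth U'=\dim Q-c$, and $\gr_\fn U'$ has Hilbert series $\mu/(1-t)^{\dim Q-c}$. So $U'$ is CM of dimension $\dim Q-c$, and $e(U')=\mu=\mu(U')$.

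Finally, $J(f)$ annihilates $U'$. The initial ideal of $J(f)$ contains $J(f^*)$, so $\dim Q/J(f)\le\dim Q-c$. Thus $U'$ is MCM over $Q/J(f)$.
\end{proof}

\begin{example}
Let $(Q,\fn)$ be a regular local ring of characteristic $p>0$. Let $(f_{ij})$ be an $m\times m'$ matrix with $f_{ij}\in\fn^{a_i+b_j}$, where all $a_i+b_j\ge1$, and let $1\le r\le\min\{m,m'\}$. Suppose that the $r\times r$ minors of $(f^*_{ij})$ generate an ideal of the expected height $(m-r+1)(m'-r+1)$. Generic determinantal rings are CM, so Theorem~\ref{thm:local} shows that $Q/I_r(f_{ij})$ has an MCM Ulrich module.
\end{example}

\begin{remark}
Two cases are left open by our argument. We do not know whether Theorem~\ref{thm:reduced} holds for nonreduced schemes in characteristic zero, where Frobenius is not available to remove the nilradical. Nor do we decide whether every local ring of positive characteristic with CM associated graded ring has an MCM Ulrich module.
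\end{remark}

\end{document}
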